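\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{defi}[lemm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Tr}{\mathcal T}
\newcommand{\PP}{\mathbb P}
\newcommand{\bp}{\mathbf p}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}

\title[Liouville components of semiclassical measures]{Fractal uncertainty and Liouville components of semiclassical measures in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every semiclassical measure on a compact hyperbolic manifold, of any dimension, is bounded below by one quarter of the Liouville measure. The constant improves to one half if the manifold has no large totally geodesic submanifold. The main tool is an uncertainty principle for singular measures whose supports need not have holes. Its proof combines an entropy argument across scales with recovery maps from quantum information theory.
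\end{abstract}

\maketitle
\addtocounter{section}{1}

A \emph{fractal uncertainty principle} limits how well a function and its Fourier transform can both concentrate near fractal sets. Dyatlov--Jin~\cite{DJ1} proved one by running Dolgopyat's argument on a tree of intervals, and Bourgain--Dyatlov~\cite{BD} proved one for regular subsets of $\R$ of any dimension below~1. Both results concern sets with holes at every scale.

A central application is to eigenfunctions. Let $M$ be a compact connected hyperbolic manifold of dimension $d+1\geq2$, and let
$$
-\Delta u_j=(d^2/4+\lambda_j^2)u_j,\qquad \|u_j\|_{L^2}=1,\qquad \lambda_j\to\infty.
$$
A probability measure $\mu$ on $S^*M$ is a \emph{semiclassical measure} if $\langle\operatorname{Op}_{1/\lambda_j}(a)u_j,u_j\rangle\to\int a\,d\mu$ for some such sequence and all $a\in C_0^\infty(T^*M)$. The quantum unique ergodicity conjecture of Rudnick--Sarnak~\cite{RS} predicts that $\mu$ is the Liouville probability measure $\mu_L$.

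Uncertainty principles for sets with holes constrain the support of $\mu$. They do not address a more basic question: \emph{can $\mu$ be singular with respect to $\mu_L$?} The closest results in the literature are the following.
\begin{itemize}
\item Anantharaman~\cite{A} and Anantharaman--Nonnenmacher~\cite{AN} bounded the entropy of $\mu$ from below, the latter by half of its maximal value.
\item Dyatlov--Jin~\cite{DJ2} showed that $\mu$ has full support when $d=1$.
\item Kim--Miller~\cite{KM}, using Cohen's uncertainty principle~\cite{C}, showed for all $d$ that the support contains the cosphere bundle of a compact totally geodesic submanifold.
\item Cohen--Dyatlov~\cite{CD} proved an uncertainty principle for nonlinear phases under weak branching assumptions, in the regime close to the volume bound. It is part of announced work on entropy for surfaces.
\item With additional symmetries more is known. Lindenstrauss~\cite{L} proved $\mu=\mu_L$ for Hecke eigenfunctions on compact congruence surfaces. Anantharaman--Silberman~\cite{AS} found a Haar component on certain spaces of higher rank.
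\end{itemize}
We show that the answer is no, in every dimension and with a universal constant.

\subsection{Statement of the results}

By a \emph{geodesic submanifold} we mean a compact immersed totally geodesic submanifold of $M$ of dimension between $1$ and $d$.

\begin{theo}\label{t:main}
Every semiclassical measure $\mu$ on $M$ satisfies
$$
\mu\geq\tfrac14\,\mu_L.
$$
If $M$ has no geodesic submanifold of dimension at least $\frac d2+1$, then $\mu\geq\frac12\mu_L$.
\end{theo}

In particular, for every open $\Omega\subset M$ and every sequence of eigenfunctions,
$$
\liminf_{j\to\infty}\int_\Omega|u_j|^2\geq\frac{\operatorname{vol}\Omega}{4\operatorname{vol}M}.
$$

To state the uncertainty principle, pass to an orientable cover and write $M=\Gamma\backslash\mathbb H^{d+1}$. Let $G=\mathrm{SO}_0(d+1,1)$, and let $\X=\Gamma\backslash G$ be the frame bundle. The group $G$ acts on $\R^d\cup\{\infty\}$ by M\"obius maps. Put
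$$
u_x(z)=z+x,\qquad a_t(z)=e^{-t}z,\qquad
\bar u_\xi(z)=\frac{z+|z|^2\xi}{1+2\xi\cdot z+|\xi|^2|z|^2}.
$$
The frame flow is $g\mapsto ga_t$. It expands $N=\{u_x\}$ and contracts $\bar N=\{\bar u_\xi\}$. We write $a^b:=a_{b\log2}$.

\begin{defi}
A Borel subset of $\X$ is \textbf{$N$-null} if it has measure zero for every probability measure invariant under some $u_x$, $x\neq0$. We define $\bar N$-null sets in the same way.
\end{defi}

Given $g,g'\in\X$, an integer $B\geq1$, and a unit vector $\psi\in L^2(\R^d)$ with unitary Fourier transform $\hat\psi$, define the \emph{position} and \emph{frequency measures} on $\X$ by
$$
f\mapsto\frac1B\sum_{b=1}^B\int f(gu_xa^b)|\psi(x)|^2\,dx,\qquad
f\mapsto\frac1B\sum_{b=1}^B\int f(g'\bar u_\xi a^b)|\hat\psi(\xi)|^2\,d\xi.
$$
The triple $(g,g',\psi)$ may be random, in which case we also take expectations.

\begin{theo}\label{t:fup}
Let $B_j\to\infty$, and assume that the position and frequency measures of $(g_j,g_j',\psi_j,B_j)$ converge weakly to $\mu^-$ and $\mu^+$. Then it is impossible that $\mu^-$ is carried by an $N$-null set and $\mu^+$ by an $\bar N$-null set.
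\end{theo}

\noindent\textbf{Remarks.}
1. The measures $\mu^\pm$ may have full support and entropy arbitrarily close to maximal. On the other hand, Theorem~\ref{t:fup} gives no rate.

\noindent 2. Theorem~\ref{t:main} falls short of quantum unique ergodicity. The proof compares just two times, one Ehrenfest time apart, and cannot go beyond $\frac12$. The same fraction occurs in the scarred eigenstates of quantum cat maps~\cite{FND}.

\noindent 3. The loss from $\frac12$ to $\frac14$ is a phenomenon of dimensions $d\geq2$. It comes from the fact that the Fourier transform exchanges the volume measures of two complementary orthogonal subspaces.

\subsection{Ideas of the proof}

Near a geodesic segment of length $\log\lambda$, an eigenfunction is described by a function $\psi$ on $\R^d$. The position of $\psi$ determines the frame at one end of the segment, and its frequency determines the frame at the other. If more than half of $\mu$ is singular, then both ends are singular with positive probability. Theorem~\ref{t:fup} and Ratner's theorem exclude this away from geodesic submanifolds.

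For Theorem~\ref{t:fup}, we zoom in on $\psi$ at a random place and scale. This gives a state on a piece of horosphere, together with a transverse coordinate $p$ of that piece. We translate the state by a small random vector.
\begin{itemize}
\item Concentration in frequency forces $p$ to have positive entropy, even for an observer who holds the state.
\item At most scales, further digits of $p$ do not help this observer to find the translation, provided that it is measured at the point $z$ where the state is located.
\item At most scales, a measurement of $z$ can be undone. Measuring again moves $z$ to a new point $z'$ in general position, again by concentration in frequency.
\item Changing $p$ moves $z$ and $z'$ by different amounts. Resampling $p$ therefore produces nonzero translations which preserve the position measure. This is impossible on an $N$-null set.
\end{itemize}
Averaging entropy over scales follows Hochman--Shmerkin~\cite{HS}. Extracting invariance from the drift between nearby leaves is in the spirit of~\cite{R,L}.

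It remains to treat the case when both ends follow geodesic submanifolds. We use the curvature of their boundary spheres to show that one of the two ends must then be in the outer third of its visit.

\subsection{Structure of the paper}
\begin{itemize}
\item In \S\ref{s:prelim} we collect facts on null sets and entropy, and two elementary lemmas.
\item In \S\ref{s:fup} we prove Theorem~\ref{t:fup}.
\item In \S\ref{s:app} we deduce Theorem~\ref{t:main}.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Null sets}

Split $\X$ into three sets according to the backward orbit, projected to $S^*M$:
\begin{itemize}
\item $\mathcal L^-$, where it equidistributes for $\mu_L$;
\item $\mathcal G^-$, where it is asymptotic to a geodesic in a geodesic submanifold;
\item $\mathcal S^-$, the rest.
\end{itemize}
There are countably many geodesic submanifolds, so these are Borel sets. They are invariant under $N$ and the flow. Define $\mathcal L^+,\mathcal G^+,\mathcal S^+$ using forward orbits.

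\begin{lemm}\label{l:ratner}
The set $\mathcal S^-$ is $N$-null, and $\mathcal S^+$ is $\bar N$-null.
\end{lemm}
\begin{proof}
Since $\mathcal S^-$ is $N$-invariant, it suffices to consider an ergodic invariant measure for a flow $\{u_{tx}\}$. By Ratner's theorem~\cite{R} this is the invariant measure on a closed orbit $\Gamma gH$, where $H\supset\{u_{tx}\}$. Since $\Gamma$ is cocompact, either $H=G$, or $H$ preserves and acts transitively on a proper totally geodesic subspace $S$ of dimension at least~2; see~\cite{Sh,KM}. In the first case the measure is carried by $\mathcal L^-$. In the second, $gS$ covers a geodesic submanifold, and $\partial S$ contains the fixed point $\infty$ of $u_x$. So the orbit lies in $\mathcal G^-$. The argument for $\mathcal S^+$ is the same.
\end{proof}

\begin{lemm}\label{l:thin}
Let $E$ be compact and $N$-null, $\theta>0$, and $0<c<C$. There exist an open set $E'\supset E$ and a number $L$ such that for all $g\in\X$:
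\begin{enumerate}
\item[(a)] the set $\{x: gu_x\in E'\}$ has density at most $\theta$ on each line segment of length at least $L$;
\item[(b)] if $n\geq L$, $c\leq|t_1|,\dots,|t_n|\leq C$, and $t$ is the sum of a uniformly random subfamily of the $t_i$, then $\PP(gu_t\in E')\leq\theta$.
\end{enumerate}
The same holds for $\bar N$.
\end{lemm}
\begin{proof}
If (a) fails, a weak limit of averages over longer and longer segments is invariant under a nontrivial $u_x$ and gives mass at least $\theta$ to $E$. For (b), as $n\to\infty$ we can find $n'\to\infty$ of the $t_i$ within $o(1/n')$ of one vector. Condition on the choices for the other indices. We obtain, up to $o(1)$, a binomial distribution on a long arithmetic progression, and conclude as before.
\end{proof}

\subsection{Entropy with quantum side information}

A \emph{state} is a positive operator of trace one on a separable Hilbert space. A \emph{channel} is a completely positive trace preserving map. We describe a random variable $X$ with finitely many values and a quantum system $W$ by their joint state $\bigoplus_x\PP(X=x)\rho_x$. A system may include classical variables. Distances between joint states are trace distances, which channels do not increase.

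With $\bar\rho=\mathbb E\rho_X$ and $D$ the relative entropy, put
$$
I(X:W)=\mathbb E\,D(\rho_X\|\bar\rho),\qquad H(X|W)=H(X)-I(X:W).
$$
For classical $Y$ put $I(X:Y|W)=H(X|W)-H(X|Y,W)$. The usual chain rules hold, and $0\leq H(X|W)\leq\log\#X$. Applying a channel to $W$ does not decrease $H(X|W)$. We use three further facts.

\smallskip
\noindent\emph{Continuity}~\cite{W}. If two joint states are at distance $\eta$, their values of $H(X|W)$ differ by at most $\eta\log\#X+C\sqrt\eta$. The bound does not involve the dimension of $W$.

\smallskip
\noindent\emph{Recovery}~\cite[Theorem~2.1]{JRSWW}. Let $\mathcal M$ be a channel. There is a channel $\mathcal R$, \emph{depending only on $\mathcal M$ and $\bar\rho$}, such that $\mathcal R\mathcal M\bar\rho=\bar\rho$ and, for every $X$,
\begin{equation}\label{e:rec}
\operatorname{dist}\big((X,\mathcal R\mathcal MW),(X,W)\big)^2\leq I(X:W)-I(X:\mathcal MW).
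\end{equation}

\smallskip
\noindent\emph{Bounded loss.} Suppose that $\mathcal M\rho=\bigoplus_z\phi_z\rho\phi_z$, where there are $Z$ self-adjoint operators $\phi_z$ and $\sum\phi_z^2=1$. Then
\begin{equation}\label{e:loss}
I(X:W)-I(X:\mathcal MW)\leq\log Z.
\end{equation}
Indeed, let $V=(\phi_z)_z$ and $c(\rho)=D(V\rho V^*\|\mathcal M\rho)$. Then $0\leq c\leq\log Z$, because $V\rho V^*\leq Z\mathcal M\rho$. The left side of~\eqref{e:loss} equals $\mathbb E\,c(\rho_X)-c(\bar\rho)$.

\subsection{Two elementary lemmas}

\begin{lemm}\label{l:slab}
Let $A\subset\R^d$ lie in the $r$-neighborhood of a union of $k$ affine subspaces. Assume that $Q\subset\R^d$ has density at most $\theta$ in every ball of radius $1/r$ in every translate of each of their normal spaces. Then in any state
$$
\PP(\text{position}\in A)+\PP(\text{frequency}\in Q)\leq1+C_k\sqrt\theta.
$$
This holds in particular if the subspaces are proper and $Q$ has density at most $\theta$ on every segment of length $1/r$.
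\end{lemm}
\begin{proof}
The sum of two projections has norm at most one plus the norm of their product. So it suffices to show $\|1_Q(D)1_A\|^2\leq C\theta$ for one subspace, of codimension $l$ say. Fix the tangential frequency. In the normal variables, the Fourier transform of a function supported in $A$ has bandwidth $r$. Hence $\sum\sup|\hat f|^2\leq Cr^l\|\hat f\|^2$, where the sum runs over a grid of cubes of side $1/r$. The claim follows.
\end{proof}

We identify the Lie algebra $\mathfrak g$ with a space of quadratic vector fields on $\R^d$.

\begin{lemm}\label{l:fields}
For each $\delta,C>0$ there is $\delta'>0$ with the following property. For each unit $v\in\mathfrak g$, the set $\{|z|\leq C:\ |v(z)|\leq\delta'\}$ lies within $\delta$ of a union of three hyperplanes.
\end{lemm}
\begin{proof}
Zeros of $v$ correspond to isotropic eigenlines of an element of $\mathfrak{so}(d+1,1)$. At most two have nonzero eigenvalue. The kernel has codimension at least two, so the remaining zeros lie in a hyperplane. Now use compactness.
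\end{proof}

\section{Proof of Theorem~\ref{t:fup}}\label{s:fup}

Assume that $\mu^-$ and $\mu^+$ are both carried by null sets. We drop the index $j$ and choose $b$ uniformly from $\{1,\dots,B\}$. The \emph{background} consists of $(g,g',\psi,b)$ and a random grid offset introduced below. Entropies are conditional on the background, and channels may depend on it. Probabilities, entropies and distances are averaged over the background and then taken in the limit $j\to\infty$ along a fixed ultrafilter. In this limit, adding a constant to $b$ changes nothing.

\subsection{Zooming in}

Let $P\subset G$ be the stabilizer of $0\in\R^d$. For $q\in P$ near $1$, bounded $s$, and $n\geq0$, we have
\begin{equation}\label{e:hol}
qu_sa^n=u_{q(s)}a^nq',\qquad q'\in P,\quad q'=1+O(|q-1|),
\end{equation}
uniformly in $n$.

Fix a finite smooth partition $\sum\chi_i^2=1$ on $\X$, with $\chi_i$ supported in a small embedded box $\{g_ipu_s: p\in P_0,\ |s|<r_0\}$. Whenever $gu_ya^b=g_ip$ with $p\in P_0$, form the function
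$$
s\mapsto2^{-bd/2}\chi_i(g_ipu_s)\psi(y+2^{-b}s),\qquad|s|<r_0.
$$
The squared norms of these functions sum to $1$. Choose one with the corresponding probability and normalize it. This gives a random \emph{label} $(i,p)$ and a random state $\rho$, which we call the \emph{zoom at depth $b$}. It has the following properties.
\begin{itemize}
\item[(Z1)] Zooming to depth $b$ and then by a further $n$ is $O(2^{-n})$-close to zooming to depth $b+n$.
\item[(Z2)] Let $s$ and $\xi$ be the position and the frequency in the state $\rho$. For fixed $l\geq0$ and $f\in C^\infty(\X)$,
$$
\mathbb Ef(g_ipu_sa^l)=\mu^-(f),\qquad
\mathbb Ef(g'a^b\bar u_\xi a^l)=\mu^+(f)+O_f(2^{-l}).
$$
\end{itemize}
For (Z1), the first cutoffs are almost constant on the supports of the second ones. In (Z2), the position statement is exact. The frequency statement holds because a Fourier multiplier smooth at scale $2^l$ commutes with the cutoffs up to $O(2^{-l})$.

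By (Z2) and Lemma~\ref{l:thin}(a), for each $\theta>0$ there exist $\delta>0$ and a set $\Xi$, depending only on the background, such that
\begin{equation}\label{e:spread}
\PP(\xi\in\Xi)\geq1-\theta,\qquad \Xi\text{ has density}\leq\theta\text{ on all segments of length }1/\delta.
\end{equation}

Take a randomly translated dyadic grid in coordinates on $P_0$. Let $p_k$ record $i$ and the cube of side $2^{-k}$ containing $p$. We also write $p_k$ for a fixed point of $P_0$ in this cube.

Let $e_l$, $l\in\mathbb Z$, be independent and uniform on $\{0,1\}^d$. Put $S_n=\sum_{l>n}2^{-l}e_l$, which is uniform on $[0,2^{-n}]^d$. Let $\Tr_s$ denote translation of states by $s$.

For a large integer $R$, take a smooth partition $\sum\phi_z^2=1$ at scale $2^{-R}$, indexed by $z\in2^{-R}\mathbb Z^d$. Let $\mathcal M$ be the corresponding measurement, as in~\eqref{e:loss}. It has $O(2^{Rd})$ possible outcomes $z$. Write $\rho_z$ for the state after the measurement.

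Finally, put $\mathsf d(p,z)=\sum_{l\geq0}(p_l^{-1}p_{l+1}(z)-z)$. Then
\begin{equation}\label{e:gauge}
\mathsf d(p,z)=q(z)-z+(\text{a function of }p_k,z)+O(4^{-k}),\qquad q=p_k^{-1}p.
\end{equation}
By~\eqref{e:hol}, translating by $\mathsf d$ compensates near $z$ for our ignorance of $p$. Define the systems
$$
W_n=(z,\ \Tr_{S_n+\mathsf d(p,z)}\rho_z).
$$
Knowing $W_n$ and $e_{n+1}$ is equivalent to knowing $W_{n+1}$ and the independent variable $e_{n+1}$.

\subsection{Two entropy estimates}

\begin{lemm}\label{l:positive}
There is $c>0$, independent of $R$ and $n$, such that for all sufficiently large $K$
$$
H(p_K|W_n)\geq cK-C_{R,n}.
$$
\end{lemm}
\begin{proof}
Regard our states as living on a fixed torus of large side $2^{n_0}$. Averaging over the translations $S_{-n_0}$ amounts to measuring the Fourier mode $\ell$. Revealing $z$ and $n+n_0$ digits costs bounded entropy. So it suffices to show $H(p_K|\ell)\geq cK$. By (Z1) we may first zoom to depth $b-K$, obtaining a state $\rho'$. We use the coordinates of depth $b$.

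We first construct a set $\Xi'$ which contains the frequency of $\rho'$ with probability at least $\frac45$, and has density at most $Ce^{-c_0K}$ in each unit cube. Take a compact $\bar N$-null set of $\mu^+$-measure at least $0.95$. Take neighborhoods $E''\Subset E'$ of it, with $E'$ as in Lemma~\ref{l:thin}(a) for $\theta=\frac1{16}$. For a large even $R_0$, consider the conditions
$$
g'a^b\bar u_\xi a^{-l}\in E'',\qquad l\in R_0\mathbb Z\cap[R_0,K-R_0].
$$
By (Z2), each holds with probability at least $0.9$. In a cube of side $2^{-l+R_0/2}$, at most $\frac1{16}$ of the subcubes of side $2^{-l-R_0/2}$ contain a point satisfying the $l$-th condition. The set $\Xi'$ where at least half of the conditions hold has the required properties.

Suppose that $H(p_K|\ell)<cK$, where $c=c_0/5$. Then with probability at least $\frac34$, the label $p_K$ lies in a set of size $e^{4cK}$ determined by $\ell$. For a given $\rho'$, each value of $p_K$ comes from $O(1)$ of the pieces at depth $b$. Indeed, two frames which are $O(2^{-K})$-close remain at bounded distance after applying $a^{-K}$, and this leaves $O(1)$ possible elements of $\Gamma$.

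The event just described is therefore represented by an operator $0\leq\Pi=\sum|\varphi\rangle\langle\varphi|\leq1$, with at most $C_Re^{4cK}$ vectors $\varphi$ for each $\ell$. These satisfy $|\hat\varphi(\xi)|\leq C_R\langle\xi-\ell\rangle^{-d-1}$. Schur's test for the Gram matrix of the functions $1_{\Xi'}\hat\varphi$ gives
$$
\|1_{\Xi'}(D)\Pi^{1/2}\|^2\leq C_Re^{4cK-c_0K}\to0.
$$
Hence $\|\Pi+1_{\Xi'}(D)\|\leq1+o(1)$. This contradicts $\frac34+\frac45>1$.
\end{proof}

\begin{lemm}\label{l:digit}
Let $\varepsilon>0$, let $R$ be large enough, and then let $k_0$ be large enough. If $k_0\leq k\leq K-3R$ and $|n-k|\leq R/2$, then
$$
I(e_{n+1}:p_K\,|\,W_n,p_k)\leq\varepsilon.
$$
\end{lemm}
\begin{proof}
Put
$$
h(n,k)=H(e_{n+1}|\Tr_{S_n}\rho,p_k),\qquad h_*=\liminf_{n\to\infty}\inf_kh(n,k).
$$
Starting from $(\Tr_{S_n}\rho,p_K)$, apply $\mathcal M$ and translate by $\mathsf d(p_K,z)$. This produces $(W_n,p_K)$, jointly with $e_{n+1}$, up to an error $O(2^{R-n}+2^{n-K})$. Here we use that a translation error of size $t$ is absorbed by the noise $S_{n+1}$ at cost $O(2^nt)$. Therefore
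$$
H(e_{n+1}|W_n,p_K)\geq h_*-\varepsilon/2.
$$

For an upper bound, fix a large $n'$ and a $k'$ with $h(n',k')\leq h_*+\varepsilon/4$. These are chosen before $R$. Starting from $(W_n,p_k)$, undo the known translation in~\eqref{e:gauge}. Then zoom by $n-n'$, using the frame $g_ip_k$ in place of $g_ip$. We compare the result with the true zoom at depth $b+n-n'$, followed by the translation $2^{n-n'}S_n$.

By~\eqref{e:hol}, a true piece with origin $y$ corresponds to a simulated piece with origin $q(y)$. Their labels differ by $O(2^{-k})$. So they give the same cube of side $2^{-k'}$, except with probability $O(2^{k'-k})$. On the support of $\phi_z$ we have
$$
q(s)=s+q(z)-z+O(2^{-k-R}).
$$
Thus the origins agree up to a translation which the noise absorbs at cost $O(2^{n-k-R})$. The cutoffs agree up to $O(2^{-n'}+2^{n-k-R})$. Finally, the earlier cutoffs $\chi_i\phi_z$ can be removed as in (Z1), at cost $O(2^{R+n'-n})$.

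All these errors are small, and $e_{n+1}$ takes only $2^d$ values. Hence $H(e_{n+1}|W_n,p_k)\leq h_*+\varepsilon/2$. Subtracting the two bounds proves the lemma.
\end{proof}

\subsection{Choice of a scale}

Fix an integer $m$, a number $\theta>0$, and an open set $E'$ with $\mu^-(E')>1-\theta$. They will be specified in~\S\ref{s:end}. We then choose the parameters
$$
r,\quad\varepsilon^{-1},\quad R,\quad k_0,\quad K
$$
in this order, each large compared with all earlier ones. The symbol $\approx$ denotes an error which can be made arbitrarily small in this way.

For a given $k$, put $S=S_{k-r}$ and $W=\mathcal M\Tr_S\rho$. The system $W$ includes the outcome $z$. Let $[\,\cdot\,]$ denote rounding down to the lattice $2^{-k-3r}\mathbb Z^d$. Let $\mathbf n$ be an independent uniform point of this lattice in $[0,2^{-k-r})^d$. Define
\begin{equation}\label{e:variables}
\bp=p_{k+3r},\qquad\bs=[S]+\mathbf n,\qquad
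\bu_y=\bs-[p_k^{-1}\bp(y)-y].
\end{equation}
Given $p_k$, the pair $(\bs,\bp)$ takes $e^{O(r)}$ values. From now on we include $p_k$ in the background.

\begin{lemm}\label{l:scale}
There is a scale $k$ with the following properties.
\begin{enumerate}
\item[(a)] $H(p_{k+m}|W)\geq cm/5$.
\item[(b)] $I(\bu_z:\bp\,|\,W)\approx0$.
\item[(c)] There is a channel $\mathcal R$ such that $(\bs,\bp,\mathcal RW)$ is $O(\sqrt\varepsilon)$-close to $(\bs,\bp,\Tr_S\rho)$.
\item[(d)] If $y$ is the position in $W$, then $\PP(g_ip_ku_{y-\bu_z}a^k\in E')\geq1-2\theta$.
\end{enumerate}
\end{lemm}
\begin{proof}
Put $F(k)=H(p_K|W_{k-r},p_k)$. By the chain rule and Lemma~\ref{l:digit},
$$
F(k)-F(k+m)\leq H(p_{k+m}|W_{k-r},p_k)+m\varepsilon.
$$
We have $F(k_0)\geq cK-O(1)$ by Lemma~\ref{l:positive}, while $F(K-O(R))=O(R)$. Also $H(p_{k+m}|p_k)\leq Cm$. Summing, we find that a proportion of the scales $k$ bounded below as $K\to\infty$ satisfies
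\begin{equation}\label{e:manyk}
H(p_{k+m}|W_{k-r},p_k)\geq cm/4.
\end{equation}

Next, reveal the variables $(p_l,e_l)$, $l>k_0$, one at a time. At each step consider how much conditional information about the new variable is lost by applying $\mathcal M$ to $\Tr_{S_{k_0}}\rho$. These losses are nonnegative, and their sum is $O(R)$ by~\eqref{e:loss}. So some $k>k_0+r$ satisfying~\eqref{e:manyk} has total loss at most $\varepsilon$ over the range $k-r<l\leq k+3r$.

Apply~\eqref{e:rec} conditionally on $p_k$ and on the digits $e_l$, $l\leq k-r$. The known translation $S_{k_0}-S$ commutes with $\mathcal M$ up to $O(2^{R-k_0})$, so it can be removed. This proves~(c).

Put $U=S-(q(z)-z)$, where $q=p_k^{-1}p$. We have $|q(z)-z|=O(2^{-k})$, whereas $S$ is uniform on a cube of side $2^{r-k}$. Therefore $(U,p,W)$ is $O(2^{-r})$-close to $(S_{k-r},p,W_{k-r})$, after the known translation in~\eqref{e:gauge}. Continuity and~\eqref{e:manyk} now give~(a).

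Replacing $\bu_z$ by $[U]+\mathbf n$ changes the joint state by $O(2^{-2r})$. Summing Lemma~\ref{l:digit} over the $4r$ digits of $[U]$, we get
$$
I(\bu_z:\bp|W)\leq4r\varepsilon+O(r2^{-r/2}),
$$
which is~(b).

Finally, $y-\bu_z=q(s)+O(2^{-k-r})$, where $s$ is the position in $\rho$. By~\eqref{e:hol}, the frame in~(d) is within $O(2^{-r})$ of $g_ipu_sa^k$. So (d) follows from (Z2).
\end{proof}

\subsection{Moving the base point}

Let $\kappa=\dim\mathfrak g$. Put $W^0=W$ and $W^{l+1}=\mathcal M\mathcal RW^l$. Let $z_l$ be the outcome contained in $W^l$. Keep a copy of each outcome and put
$$
\widehat W=(W^\kappa,z_0,\dots,z_\kappa).
$$

\begin{lemm}\label{l:move}
We have $H(p_{k+m}|\widehat W)\geq cm/6$, and
\begin{equation}\label{e:allz}
I(\bu_{z_l}:\bp\,|\,\widehat W)\approx0\qquad\text{for all }0\leq l\leq\kappa.
\end{equation}
Moreover, there is $c_\theta>0$ such that, with probability at least $1-C\sqrt\theta$,
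\begin{equation}\label{e:generic}
\max_l|v(z_l)|\geq c_\theta\|v\|\qquad\text{for all }v\in\mathfrak g.
\end{equation}
\end{lemm}
\begin{proof}
By Lemma~\ref{l:scale}(c), each $(\bs,\bp,W^l)$ is $O(\sqrt\varepsilon)$-close to $(\bs,\bp,W)$. Put $V=(W^l,z_0,\dots,z_l)$. Then
$$
H(\bs,\bp|W)\leq H(\bs,\bp|V)\leq H(\bs,\bp|\widehat W)\leq H(\bs,\bp|W^\kappa)\approx H(\bs,\bp|W).
$$
So $(\bs,\bp)$ has almost the same entropy given any of $V$, $\widehat W$, $W^l$.

The last two systems are obtained from $V$ by channels which retain $z_l$. Let $X,Y$ be functions of $(\bs,\bp,z_l)$. In the identity
$$
H(\bs,\bp|\cdot)=H(Y|\cdot)+H(X|Y,\cdot)+H(\bs,\bp|X,Y,\cdot),
$$
no term decreases under these channels, and the sum is almost unchanged. Hence $H(X|Y,\widehat W)\approx H(X|Y,W^l)$. The two entropy statements now follow from Lemma~\ref{l:scale}(a),(b).

Next, the frequency in $\mathcal RW^l$ lies in the set $\Xi$ of~\eqref{e:spread} with probability at least $1-2\theta$. Apply Lemma~\ref{l:slab} to its conditional states given $z_0,\dots,z_l$, and average. We find that $z_{l+1}$ is at distance at least $\delta/2$ from any three hyperplanes chosen in terms of the previous outcomes, except with probability $C\sqrt\theta$.

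At step $l=1,\dots,\kappa$, choose a unit $v_l\in\mathfrak g$ annihilated by the linear functionals chosen so far. By Lemma~\ref{l:fields}, we have $|v_l(z_l)|\geq\delta'$ except with probability $C\sqrt\theta$. Take $v\mapsto v(z_l)\cdot v_l(z_l)$ as the next functional. Each new functional is at distance at least $\delta'^2$ from the span of the previous ones, which gives~\eqref{e:generic}.
\end{proof}

\subsection{End of the proof}\label{s:end}

Apply~\eqref{e:rec} to the system $(\bp,\widehat W)$ and the channel which discards $\bp$, separately for each value of $z_0,\dots,z_\kappa$. We obtain a channel $\mathcal R':\widehat W\to(\bp,\widehat W)$ which does not change the $z_l$. It does not depend on the variable $X$ in~\eqref{e:rec}. So~\eqref{e:allz} gives
\begin{equation}\label{e:resample}
(\bu_{z_l},\mathcal R'\widehat W)\approx(\bu_{z_l},\bp,\widehat W)\qquad\text{for every }l.
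\end{equation}

Apply $\mathcal R'$ repeatedly, producing labels $\bp_1,\bp_2,\dots$ and systems $\widehat W_1,\widehat W_2,\dots$ By~\eqref{e:variables}, the difference $t_l(\bp):=\bu_{z_l}-\bu_{z_\kappa}$ does not depend on $\bs$. Put
$$
\Delta_{l,\alpha}=t_l(\bp_{2\alpha-1})-t_l(\bp_{2\alpha})=O(2^{-k}).
$$
We claim that for each fixed $n$, each $l$, and each $J\subset\{1,\dots,n\}$,
\begin{equation}\label{e:cube}
\Big(\bu_{z_\kappa}+\sum_{\alpha\in J}\Delta_{l,\alpha},\ \widehat W_{2n}\Big)\approx(\bu_{z_\kappa},\widehat W).
\end{equation}
Indeed, suppose that a variable $\bu$ and the current system are jointly close to $(\bu_{z_\kappa},\widehat W)$. By~\eqref{e:resample}, this remains true after applying $\mathcal R'$, which handles the indices outside $J$. If we also add $t_l$ of the new label to $\bu$, the pair becomes close to $(\bu_{z_l},\widehat W)$. Now apply $\mathcal R'$ again and subtract $t_l$ of the next label. By~\eqref{e:resample} for the index $l$, the pair is again close to $(\bu_{z_\kappa},\widehat W)$. Induction gives~\eqref{e:cube}.

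We next show that the increments are often large. The label $\bp_2$ is produced from $\widehat W_1$. By Lemma~\ref{l:move}, the cube of side $2^{-k-m}$ containing $\bp_1$ therefore has entropy at least $cm/6$ given $\bp_2$. This entropy is also at most
$$
C+Cm\,\PP(|\bp_1-\bp_2|\geq2^{-k-m}).
$$
Fix $m$ large. Then this probability is at least a constant $c_1>0$ which depends only on $c$ and $d$.

Put $c_2=c_1/(2\kappa)$. Fix $\theta<c_2/20$ so small that~\eqref{e:generic} fails with probability at most $c_1/2$. Let
$$
v=\log(p_k^{-1}\bp_1)-\log(p_k^{-1}\bp_2),
$$
an element of the Lie algebra of $P$. Then $\Delta_{l,1}=v(z_\kappa)-v(z_l)+O(2^{-k-3r})$. Since $v(0)=0$, the field $v-v(z_\kappa)\in\mathfrak g$ has norm at least $\|v\|/C$. Apply~\eqref{e:generic} to this field. We find an index $l$ and a constant $c_3=c_3(m,\theta)>0$ such that
$$
\PP(|\Delta_{l,\alpha}|\geq c_32^{-k})\geq c_2
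$$
for $\alpha=1$, and hence for every $\alpha$. With probability at least $c_2/2$, at least $c_2n/2$ of the first $n$ increments satisfy this lower bound.

Take a compact $N$-null set $E$ with $\mu^-(E)>1-\theta$. Choose $E'$ and $L$ by Lemma~\ref{l:thin}(b), for steps of size between $c_3$ and $C$ and probability $\frac12$. Fix $n\geq2L/c_2$. All these choices are made before $r$.

Let $y$ be the position in $\widehat W_{2n}$, and let $J$ be an independent uniformly random subset of $\{1,\dots,n\}$. Consider the frame
$$
g_ip_ku_{y-\bu_{z_\kappa}}a^k\,u_{-2^k\sum_{\alpha\in J}\Delta_{l,\alpha}}.
$$
By~\eqref{e:cube} and Lemma~\ref{l:scale}(c),(d), it lies in $E'$ with probability at least $1-3\theta$. Conditioning on everything except $J$ and using Lemma~\ref{l:thin}(b), we see that the same probability is at most $1-c_2/4$. This contradiction proves Theorem~\ref{t:fup}.\qed

\section{Application: semiclassical measures}\label{s:app}

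\subsection{Wave packets}

We use the representation theoretic form of the microlocal lift; see~\cite{SV,NV}. Let $u=u_j$ define $\mu$, and put $T=\log(2\lambda)$. We pass to subsequences freely.

The function $u$ generates a spherical principal series in $L^2(\X)$. Thus there is an isometry $\iota:L^2(\R^d)\to L^2(\X)$ with
$$
\iota(\pi(g')v)(g)=\iota(v)(gg'),\qquad
\pi(g)v=|(g^{-1})'|^{d/2-i\lambda}\,v\circ g^{-1}.
$$
Here $\pi(u_x)$ is translation by $x$. For $v$ in a bounded subset of $C_0^\infty$ and $|\xi|\leq e^{T/2}$, Taylor's formula gives
\begin{equation}\label{e:heis}
\pi(\bar u_{e^{-T}\xi})v=e^{-i\xi\cdot x}v+O_{L^2}(e^{-T}\langle\xi\rangle^2).
\end{equation}
Fix a real even unit vector $w\in C_0^\infty(\R^d)$. Put $w_t=\pi(a_t)w$ and define the probability measures $m_t=|\iota(w_t)|^2\,dg$. If $g$ has law $m_t$, then $ga_s$ has law $m_{t-s}$.

\begin{lemm}\label{l:lift}
There is a flow invariant probability measure $\tilde\mu$ on $\X$, projecting to $\mu$ or to its time reversal, with the following properties. Let $g$ have law $\tilde\mu$.
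\begin{itemize}
\item If $t\to\infty$ and $T-t\to\infty$, then $m_t\to\tilde\mu$.
\item For fixed $t$, the limit of $m_t$ is the law of $gu_{e^{-t}x}$, where $x$ is independent with density $w^2$.
\item The limit of $m_T$ is the law of $g\bar u_\xi$, where $\xi$ is independent with density $|\hat w|^2$.
\end{itemize}
\end{lemm}
\begin{proof}
Put $h=1/\lambda$, and realize $\pi$ on $L^2(\mathbb S^d)$. The operators $-ih\,d\pi(X)$, $X\in\mathfrak g$, are semiclassical differential operators. Their symbols embed $T^*\mathbb S^d$ as a coadjoint orbit. Let $o$ be the zero covector at $x=0$; it is fixed by $a_t$.

For $f\in C^\infty(\X)$ put $A_f=\iota^*f\iota$. We have $\|A_f\|\leq\sup|f|$ and $[d\pi(X),A_f]=A_{Xf}$. By Beals's commutator characterization~\cite[Theorem~8.3]{Z}, $A_f$ is pseudodifferential on compact subsets of phase space. Along a subsequence its symbol converges to a function $\sigma_f$. Put $\tilde\mu(f)=\sigma_f(o)$. Equivariance gives $\sigma_f(g\cdot o)=\tilde\mu(f(\cdot\,g^{-1}))$.

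This proves flow invariance. The three limits follow by integrating $\sigma_f$ against the semiclassical defect measures of $w_t$. These are, respectively, the point mass at $o$, a measure on the zero section $N\cdot o$, and a measure on the fiber $\bar N\cdot o$.

Finally, $u$ corresponds to a constant function on $\mathbb S^d$. Its defect measure is uniform on $\mathrm{SO}(d+1)\cdot o$. For each polynomial $Q$ we therefore have
$$
\langle fQ(-ihX)u,u\rangle\to\int_{\mathrm{SO}(d+1)}\tilde\mu(f(\cdot\,k^{-1}))\,Q(k\cdot o)\,dk.
$$
Sums of the expressions on the left include the matrix elements of all semiclassical differential operators on $M$. This identifies the projection of $\tilde\mu$.
\end{proof}

Time reversal does not affect Theorem~\ref{t:main}, so we ignore it. The next lemma extends flow invariance to observables of orbit segments shorter than $T$.

\begin{lemm}\label{l:stat}
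Fix $\eta>0$. Assume that $|F|\leq CT$, and that for all $g$ and all $|x|,|\xi|\leq e^{\eta T}$,
$$
|F(gu_{e^{-t}x}\bar u_{e^{t-T}\xi})-F(g)|\leq e^{-\eta T}.
$$
Then $m_t(F)-m_{t'}(F)$ is exponentially small in $T$ for $|t-t'|\leq1$.
\end{lemm}
\begin{proof}
We may take $t=0$. Expand $|w_{t'}\rangle\langle w|$ as an integral of phase space translations, with Schwartz coefficient. Replace each translation by $\pi(u_x\bar u_{e^{-T}\xi})$ and call the resulting operator $V$. By~\eqref{e:heis} and the hypothesis, we have
$$
Vw=w_{t'},\qquad V^*w_{t'}=w,\qquad [A_F,V]=0,
$$
up to exponentially small errors. The claim follows.
\end{proof}

For $0\leq t\leq T/3$ and $g\in\X$, define a function of $x\in\R^d$ by
\begin{equation}\label{e:model}
\psi_g(x)=\iota\big(w\cdot\pi(u_x)w_t\big)(g).
\end{equation}
Then $\int\|\psi_g\|^2\,dg=1$. Choose $g$ with density $\|\psi_g\|^2$ and normalize $\psi_g$. We may now measure either the position $x$ or the frequency $\xi$. In total variation,
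\begin{equation}\label{e:marg}
\operatorname{Law}(gu_x)=m_t+O(e^{-t}),\qquad
\operatorname{Law}(g\bar u_{e^{-T}\xi})=m_0+o(1).
\end{equation}
The first formula follows by replacing $w$ in~\eqref{e:model} with its value $w(x)$. The second follows from $\hat\psi_g(\xi)=\hat w_t(\xi)\iota(e^{-i\xi\cdot x}w)(g)$ and~\eqref{e:heis}. Note also that $g\bar u_{e^{-T}\xi}a_{-T}=ga_{-T}\bar u_\xi$.

\subsection{The two ends of a long segment}

Let $\nu$ be the limit law of $(g,ga_{-T})$, where $g$ has law $m_0$. By the ergodic theorem and recurrence, the backward and forward partitions of \S\ref{s:prelim} agree $\tilde\mu$-almost everywhere. Put
$$
\ell=\tilde\mu(\mathcal L^\pm),\qquad\gamma=\tilde\mu(\mathcal G^\pm).
$$
Then $\mu\geq\ell\mu_L$, and $\gamma$ is the mass of the frames tangent to geodesic submanifolds. By Lemma~\ref{l:lift}, the first marginal of $\nu$ gives $\mathcal L^-,\mathcal G^-$ the masses $\ell,\gamma$. The second marginal does the same for $\mathcal L^+,\mathcal G^+$.

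\begin{prop}\label{p:ends}
The measure $\nu$ has the following properties.
\begin{enumerate}
\item $\nu(\mathcal S^-\times\mathcal S^+)=0$.
\item $\nu(\mathcal G^-\times\mathcal S^+)=\nu(\mathcal S^-\times\mathcal G^+)=0$.
\item $\nu(\mathcal G^-\times\mathcal G^+)=0$ if all geodesic submanifolds have dimension less than $\frac d2+1$.
\item In general, $\nu(\mathcal G^-\times\mathcal G^+)\leq\frac23\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Each end lies outside its set $\mathcal L^\pm$ with probability $1-\ell$. So parts (1) and (2) give
$$
2(1-\ell)-1\leq\nu(\mathcal G^-\times\mathcal G^+).
$$
In case~(3) we get $\ell\geq\frac12$. In general the right side is at most $\frac23(1-\ell)$, and we get $\ell\geq\frac14$.
\end{proof}

\begin{proof}[Proof of part (1)]
Suppose that $\nu_0=\nu(\mathcal S^-\times\mathcal S^+)>0$. Fix $B$ and use~\eqref{e:model} with $t=2B$. Let $f:\X\to[0,1]$ be continuous and $\eta$-close to $1_{\mathcal S^\pm}$ in $L^1(\tilde\mu)$. For large $s$, reweight the law of $g$ by
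$$
F(g)=f(ga_{-s})f(ga_{s-T}).
$$
As $s\to\infty$, the values of $F$ at $g$, $gu_x$, and $g\bar u_{e^{-T}\xi}$ agree in probability. By~\eqref{e:marg} and Lemma~\ref{l:lift}, the mean of $F$ is then $\nu_0+O(\eta)$.

Consider the position and frequency measures of $(g,ga_{-T},\psi_g,B)$ under the new law. For the first, bound $F$ by its first factor; for the second, by its second factor. Let $j\to\infty$, then $s\to\infty$, then $\eta\to0$, and finally $B\to\infty$. By Lemma~\ref{l:lift} and the flow invariance of $\mathcal S^\pm$, all limits of both measures are bounded by $\nu_0^{-1}\tilde\mu|_{\mathcal S^\pm}$. A diagonal sequence contradicts Theorem~\ref{t:fup} and Lemma~\ref{l:ratner}.
\end{proof}

\subsection{Visits to geodesic submanifolds}

We now prove parts (2)--(4). By countable additivity, we may replace $\mathcal G^\pm$ by the sets defined by a finite family of geodesic submanifolds. Let $\gamma_0\leq\gamma$ be their $\tilde\mu$-measure. A \emph{lift} will mean a lift of a member of this family to $\mathbb H^{d+1}$.

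In the hyperboloid model, let $e_+,e_-$ be the null vectors representing $0,\infty$, normalized by $\langle e_+,e_-\rangle=-2$. Given a lift and a frame $g$, project onto the Lorentz orthogonal complement of the lift, which is Euclidean. Let $\alpha,\beta$ be the projections of $ge_+,ge_-$, and let $\Lambda x$ be the projection of $gx$ for $x\in\R^d$. Then
\begin{equation}\label{e:quad}
\begin{aligned}
\alpha(gu_x)&=\alpha+2\Lambda x+|x|^2\beta,&\beta(gu_x)&=\beta,\\
\beta(g\bar u_\xi)&=\beta+2\Lambda\xi+|\xi|^2\alpha,&\alpha(g\bar u_\xi)&=\alpha,
\end{aligned}
\end{equation}
and $\Lambda\Lambda^*=1+O(|\alpha||\beta|)$.

Put $\tau_+=-\log|\alpha|$ and $\tau_-=-\log|\beta|$. We have $\tau_\pm(ga_s)=\tau_\pm(g)\mp s$, and the orbit is near the lift during $[-\tau_-,\tau_+]$. For any given frame, only boundedly many lifts have $\tau_\pm\geq-C$.

Fix a small $\epsilon>0$ and put $T_*=(\frac23-\epsilon)T$. From now on we use~\eqref{e:model} with $t=T/3$.

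\begin{lemm}\label{l:long}
Under $m_{T/3}$, the probability that some lift has $\tau_-\geq T_*$ and $\tau_+\geq T_*/2$ is at most $C\epsilon+o(1)$.
\end{lemm}
\begin{proof}
Let $\chi$ increase smoothly from $0$ to $1$ on $[-1,0]$. For $0\leq a+b\leq(1-\epsilon)T$, consider the $m_s$-expectation of
$$
\sum_{\text{lifts}}\chi(\tau_+-a)\chi(\tau_--b),\qquad a+\epsilon T/3\leq s\leq T-b-\epsilon T/3.
$$
By~\eqref{e:quad} and Lemma~\ref{l:stat}, this equals $n(a+b)+o(1)$ for a bounded function $n$. Taking differences in $a$, and then in $b$, shows that $n$ is decreasing and convex up to $o(1)$. In particular,
$$
n(T/2-\epsilon T)-n(T/2+3\epsilon T)\leq C\epsilon+o(1).
$$

Fix $g$ and a lift with $\tau_+(g)\geq-\epsilon T$ and $\tau_-(g)\geq T/2$. The condition $\tau_+(gu_x)\geq2\epsilon T$ confines $x$ to a slab of width $O(e^{-2\epsilon T})$. For $|\xi|\leq e^{2T/5}$, the condition $\tau_-(g\bar u_{e^{-T}\xi})\geq(1-\epsilon)T-C$ confines $\xi$ to a parallel slab of width $O(e^{\epsilon T})$. By Lemma~\ref{l:slab}, the two probabilities sum to at most $1+o(1)$.

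Summing over such lifts and using~\eqref{e:marg}, we get
$$
n(T/2+3\epsilon T)+n((1-2\epsilon)T)\leq n(T/2-\epsilon T)+o(1).
$$
Hence $n((1-2\epsilon)T)\leq C\epsilon+o(1)$. Since $\frac32T_*>(1-2\epsilon)T$, the lemma follows.
\end{proof}

Fix a large $L$. Call a lift a \emph{front lift} of $g$ if $\tau_-(g)>3L$ and $\tau_+(g)>-L$. Call it a \emph{back lift} of $g'$ if $\tau_+(g')>3L$ and $\tau_-(g')>-L$. We choose $L$ so that equality in these conditions has $\nu$-measure zero. Then $g$ and $g\bar u_{e^{-T}\xi}$ have the same front lifts with probability $1-o(1)$.

Write $o_L(1)$ for errors which vanish as $j\to\infty$ and then $L\to\infty$. By Lemma~\ref{l:lift}, the event $\mathcal F$ that $g$ has a front lift has probability $\gamma_0+o_L(1)$. It contains $\mathcal G^-$ up to $\nu$-measure $o_L(1)$. The same holds for back lifts and $\mathcal G^+$.

For $g\in\mathcal F$ and a large number $\sigma=\sigma(g)$, let $A(g)$ be the set of $x\in\operatorname{supp}\psi_g$ such that some lift has $\tau_\pm(gu_x)\geq\sigma-1$. By~\eqref{e:quad}, it lies within $O(e^{-\sigma})$ of boundedly many proper affine subspaces. Suppose that $Q(g)$ satisfies the density condition of Lemma~\ref{l:slab} at the length $e^\sigma$. Averaging that lemma over $g$ gives
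\begin{equation}\label{e:excl}
\PP(\mathcal F,\ \xi\in Q(g))\leq\gamma_0-\PP(\mathcal F,\ x\in A(g))+C\sqrt\theta+o_L(1).
\end{equation}
If $\sigma>3L+1$ is constant, then $\PP(\mathcal F,\ x\in A(g))\geq\gamma_0-o(1)$, because $m_{T/3}\to\tilde\mu$.

All of this also holds with the two ends exchanged. To see it, replace $g$ by $ga_{T/3}$ in the model and rescale $x,\xi$. Then the position marginal in~\eqref{e:marg} is $m_0$. The frequency marginal, viewed at the back end, is $m_{2T/3}$. The variable $\xi$ is bounded outside an event of arbitrarily small probability, and~\eqref{e:quad} is symmetric.

\begin{proof}[Proof of part (2)]
Let $E\subset\mathcal S^+$ be compact, with almost all of its $\tilde\mu$-mass. Take $E'$ from Lemma~\ref{l:thin}(a). For large $s$ put
$$
Q(g)=\{\xi:ga_{-T}\bar u_\xi a_s\in E'\}.
$$
This set has density at most $\theta$ on all sufficiently long segments. Apply~\eqref{e:excl} with a large constant $\sigma$. Its right side is arbitrarily small. By~\eqref{e:marg} and Lemma~\ref{l:lift}, its left side is at least $\nu(\mathcal G^-\times\mathcal S^+)$, up to an arbitrarily small error. The other equality follows by exchanging the ends.
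\end{proof}

\begin{proof}[Proof of part (3)]
Let $Q(g)$ be the set of $\xi$ such that $ga_{-T}\bar u_\xi$ has a back lift. By~\eqref{e:quad}, in each ball of radius $e^{2L}$ this set lies within $O(e^L)$ of boundedly many affine subspaces. Their normal spaces have dimension greater than $d/2$, and so do those of the subspaces defining $A(g)$. Thus any two of these normal spaces share a line. The density condition therefore holds with $\theta=Ce^{-L}$, and we conclude by~\eqref{e:excl}.
\end{proof}

\begin{proof}[Proof of part (4)]
Let $\tau(g)$ be the least value of $\tau_-$ among the front lifts of $g$. Let $\tau'(g)$ be the least value of $\tau_+$ among the back lifts of $ga_{-T}$. By symmetry, it suffices to show that
\begin{equation}\label{e:third}
m_0\big(\text{both kinds of lifts exist, and }\tau'\leq\tau\big)\leq\tfrac13\gamma_0+C\epsilon+o_L(1).
\end{equation}

If $\tau(g)>T_*$, put $A(g)=\emptyset$ and $Q(g)=\R^d$. Otherwise put $\sigma=\tau(g)/2+2L$, and let $Q(g)$ be the set of $\xi$ such that $ga_{-T}\bar u_\xi$ has a back lift with $\tau_+\leq\tau(g)+1$. By~\eqref{e:marg}, the left side of~\eqref{e:third} is at most the left side of~\eqref{e:excl}, up to $o(1)$.

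We check the density condition by the linearization argument of Dani--Margulis~\cite{DM}. Take a segment of length $e^\sigma$ and a lift with $e^{-\tau(g)-1}\leq|\alpha|<e^{-3L}$. Along the segment, $\beta$ is a quadratic polynomial with leading coefficient $\alpha$. So it reaches size at least $e^{4L}/C$. By the Remez inequality, the set $\{|\beta|<e^L\}$ occupies at most a fraction $Ce^{-L}$ of each component of $\{|\beta|<e^{3L}\}$. The latter sets have bounded overlap as the lift varies. Thus~\eqref{e:excl} holds with $\theta=Ce^{-L}$.

It remains to bound $\PP(\mathcal F,\ x\in A(g))$ from below. Call a frame \emph{early} if some lift satisfies
$$
4L-1\leq\tau_-\leq\min(2\tau_+-4L,\ T_*).
$$
If $gu_x$ is early, then this lift is a front lift of $g$. Therefore $\tau(g)\leq\tau_-\leq T_*$ and $x\in A(g)$.

Define
$$
\Phi=\max_{\text{lifts}}\ \min(\tau_-,\ 2\tau_+-4L),
$$
truncated to the interval $[4L,T_*]$. Lemma~\ref{l:stat} applies to $\Phi$ at $t=T/3$. So the increment $\Phi(ga_1)-\Phi(g)$ has mean $o(1)$ under $m_{T/3}$. This increment is always at most $1$. If $g$ is not early, it is nonpositive, and it equals $-2$ when $4L+2<\Phi(g)<T_*$.

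The last condition holds with probability at least $\gamma_0-C\epsilon-o(1)$, by Lemmas~\ref{l:lift} and~\ref{l:long}. The probability $p$ of being early thus satisfies
$$
p\geq2(\gamma_0-C\epsilon-p)-o(1).
$$
Hence $p\geq\frac23\gamma_0-C\epsilon-o(1)$. Substituting into~\eqref{e:excl} gives~\eqref{e:third}. Letting $L\to\infty$ and $\epsilon\to0$ completes the proof.
\end{proof}

\end{document}
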